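\documentclass{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\htop}{h_\mathit{top}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\inter}{\mathrm{int}\,}

\begin{document}

\title{Period Doubling Forced by Area Contraction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 37C25; Secondary 37B40, 37E30}

\begin{abstract}
An interval map with zero topological entropy has only periods which are powers of two.
We prove results of the same kind for $C^2$ embeddings of a ball which contract two-dimensional areas, by cutting the ball along finitely many approximate stable manifolds.
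In every dimension, zero entropy implies that each ergodic measure is periodic or is an adding machine on $\Z/m\times\Z_2$.
In dimension two it implies that all periods lie in finitely many sequences $m2^k$.
This restriction was conjectured by Tresser, and was known under the additional hypothesis of mild dissipation.
\end{abstract}

\maketitle

%*****************************************************************

\section{Introduction}
\label{sec:Introduction}

Let $f$ be a $C^2$ embedding of a closed ball $B\subset\R^d$ into its interior.
We call $f$ \emph{area-contracting} if its derivative decreases the area of every parallelogram; for $d=2$ this means $|\det Df|<1$.
Such a map can stretch in only one direction at a time, so one may hope that it behaves like a map of the interval.
For interval maps, zero entropy leaves room for no periods except powers of two.

In 1983 Tresser conjectured that, generically, an area-contracting embedding of the disc on the boundary of positive entropy has, up to finitely many exceptions, exactly the periods $m2^k$, $k\ge0$, for some $m$ (see \cite[\S1]{CPT}).
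The topology of the disc imposes no such restriction, since periodic orbits can revolve about one another with arbitrary ratios of periods without creating entropy \cite{GST}.
The strongest result so far is that of Crovisier, Pujals and Tresser \cite{CPT}.
They assume that $f$ is \emph{mildly dissipative} in the sense of Crovisier and Pujals \cite{CP}, meaning that typical stable curves of every ergodic measure other than a sink run across the whole disc.
They then show that zero entropy confines the periods to finitely many doubling sequences, and that the aperiodic dynamics is carried by odometers.
Their hypothesis is verified in \cite{CP} for H\'enon maps with Jacobian of modulus less than $\frac14$, but it fails for some area-contracting maps.
Their proof is two-dimensional.

Our aim is to remove this hypothesis and, as far as we can, the restriction on the dimension.
Suppose that $f$ is area-contracting and has zero topological entropy.
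We prove three results.
\begin{itemize}
\item If $d=2$, there is an odd number $m$ such that every period of $f$ divides $m2^k$ for some $k$ (Theorem~\ref{thm:disc}).
\item For any $d$, every ergodic measure is either carried by a periodic orbit, or isomorphic to addition of $(1,1)$ on $\Z/m\times\Z_2$, where $m$ is odd and $\Z_2$ is the group of dyadic integers (Theorem~\ref{thm:measures}).
\item For any $d$, the conclusion of the first result holds unless periodic orbits of unbounded period accumulate on a saddle (Theorem~\ref{thm:periods}).
\end{itemize}
The first result is the restriction on periods in Tresser's conjecture, with finitely many sequences as in \cite{CPT}, and it needs no genericity.
We do not prove the complementary assertion that a map on the boundary of positive entropy actually has a full cascade.

One step of the method is in the spirit of Collins' theory of trellises \cite{Collins}.
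There, finitely many pieces of stable manifold are turned into cross-cuts of a surface, and knowing where the cross-cuts are mapped is enough to force itineraries through the regions between them.
Our stable manifolds need not cut anything.
We show that area contraction supplies substitutes: separating hypersurfaces which a chosen iterate shrinks almost to points.
Six of these, suitably placed, force a shift on two symbols.
A counting argument shows that the only way to avoid such a configuration is by period doubling.

In Section~\ref{sec:Area} we collect the results we quote, and show that the attractor of $f$ resembles a tree.
In Section~\ref{sec:Trellis} we construct the cross-cuts and obtain a criterion for positive entropy.
In Section~\ref{sec:Combinatorics} we deduce the results which hold in all dimensions, and in Section~\ref{sec:Disc} we complete the planar case.
Section~\ref{sec:Examples} contains examples, including the H\'enon family.

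%*****************************************************************

\section{Area-Contracting Maps}
\label{sec:Area}

\subsection{Definitions and Known Results}

\begin{definition}[Area-contracting map]
Let $B\subset\R^d$ be a closed round ball, $d\ge2$.
A $C^2$ embedding $f:B\to\inter B$ is \emph{area-contracting}, with constant $b<1$, if the two largest singular values of $Df$ satisfy $\sigma_1\sigma_2\le b$ everywhere.
Its \emph{attractor} is $\Lambda=\bigcap_nf^n(B)$.
\end{definition}

Throughout the paper $f$ is such a map.
The iterate $f^n$ is area-contracting with constant $b^n$, and $f$ restricts to a homeomorphism of $\Lambda$.
The two largest Lyapunov exponents of an ergodic measure satisfy $\lambda_1+\lambda_2\le\log b$, so all exponents but $\lambda_1$ are negative.
A periodic orbit is a \emph{sink} if $\lambda_1<0$ and a \emph{saddle} if $\lambda_1>0$.
The \emph{odd part} of $m2^k$, with $m$ odd, is $m$.

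\begin{theorem}[Katok \cite{Katok}]
\label{thm:katok}
A $C^2$ diffeomorphism with a compactly supported non-atomic ergodic measure having no zero exponent has positive topological entropy.
\end{theorem}

Thus if $\htop(f)=0$, every non-atomic ergodic measure has $\lambda_1=0$.
The next result is used only in Section~\ref{sec:Disc}.
It is a special case of \cite[Proposition H]{LT}, since a Hausdorff limit of periodic orbits lies in a single Birkhoff recurrence class.

\begin{theorem}[Le Calvez and Tal]
\label{thm:LT}
Let $g$ be an orientation-preserving homeomorphism of $S^2$ with zero entropy and at least three fixed points.
Let $Y$ be a Hausdorff limit of periodic orbits, and suppose $Y$ contains two fixed points.
Then some iterate of $g$ fixes every recurrent point of $Y$.
\end{theorem}

\subsection{Hulls}

We begin with the covering estimate of Douady and Oesterl\'e \cite{DO}.

\begin{lemma}
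\label{lem:content}
If $b\le10^{-4}$, there is a constant $C$ such that for every $n$ the set $f^n(B)$ is covered by finitely many balls whose radii satisfy $\sum r_i^2\le Cb^{n/2}$.
\end{lemma}

\begin{proof}
At a point $x\in B$ put $s=\min(\sqrt b,b/\sigma_1)$.
Then $s\ge\sigma_2$, and $s$ is bounded away from zero.
If $r$ is small, uniformly in $x$, then $f$ maps the points within $r$ of $x$ to within $2sr$ of a segment of length $2\sigma_1r$.
Their image is therefore covered by at most $\sigma_1/s+1$ balls of radius $3sr\le r$ with centres in $B$.
The squares of these radii add up to at most $18br^2\le\sqrt b\,r^2$.
Start with a fine cover of $B$ and iterate.
\end{proof}

\begin{lemma}
\label{lem:tree}
The intersection of two subcontinua of $\Lambda$ is connected or empty.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:content}, applied to an iterate, $\Lambda$ has zero two-dimensional Hausdorff measure.
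Hence its topological dimension is at most one, and every map from a closed subset of $\Lambda$ to the circle extends to $\Lambda$ \cite[Chapters VI and VII]{HW}.
It then extends to some cell $f^n(B)$, so it is null-homotopic.
But the union of two continua with disconnected intersection maps essentially to the circle.
\end{proof}

\begin{definition}[Hulls]
The \emph{hull} $[u,v]$ of $u,v\in\Lambda$ is the intersection of all subcontinua of $\Lambda$ containing $u$ and $v$.
A subset of $\Lambda$ is \emph{convex} if it contains the hull of any two of its points.
\end{definition}

By Lemma~\ref{lem:tree}, hulls are continua.
They are convex, and
$$f[u,v]=[f(u),f(v)],\qquad [u,w]\subset[u,v]\cup[v,w].$$
In particular, two convex sets which meet have convex union.
The function $\dist(w,[u,v])$ is the maximum of $\dist(w,L)$ over continua $L\subset\Lambda$ containing $u$ and $v$.
It is therefore upper semicontinuous, which takes care of measurability below.

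%*****************************************************************

\section{Approximate Trellises}
\label{sec:Trellis}

In this section we assume $b\le10^{-4}$, which can be arranged by passing to an iterate.

\subsection{Regular Points}

\begin{definition}[Slow measures]
An ergodic probability measure $\nu$ is \emph{slow} if $\lambda_1\ge0$ and $\int\log^+\|Df\|\,d\nu\le|\log b|/240$.
\end{definition}

The negative exponents of a slow measure define an invariant field of hyperplanes $E_x$ almost everywhere.
Let $M_k(x)$ be the norm of the map $\R^d/E_x\to\R^d/E_{f^k(x)}$ induced by $Df^k$.
Area contraction gives
\begin{equation}
\label{eq:stable}
\|Df|_{E_x}\|\le b/M_1(x).
\end{equation}

\begin{definition}[Regular points]
A point $x$ is \emph{regular} if $b^{k/40}\le M_k(x)\le b^{-k/40}$ for all $k\ge0$.
\end{definition}

\begin{lemma}
\label{lem:regular}
The regular points of a slow measure have measure at least $\frac23$.
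\end{lemma}

\begin{proof}
Since $M_1\le\|Df\|$ and $\int\log M_1\,d\nu=\lambda_1\ge0$, we have $\int|\log M_1|\,d\nu\le|\log b|/120$.
Apply the maximal ergodic inequality to $|\log M_1|$.
\end{proof}

\subsection{Cutting}

\begin{definition}[Cross-cuts]
A \emph{cross-cut} of a simply connected domain $\Omega\subset\R^d$ is a connected hypersurface without boundary which is closed in $\Omega$.
Its complement in $\Omega$ has two components, called its \emph{sides}.
\end{definition}

A path which meets a cross-cut only once, and crosses it there, has its ends on different sides.
Two points are \emph{asymptotic} if the distance between their forward iterates tends to zero.

\begin{theorem}[Cutting]
\label{thm:cut}
There are a domain $\Omega=f^{n_0}(\inter B)$ and numbers $r>0$ and $k_0$, depending only on $f$, such that the following holds at every regular point $x$ of every slow measure.

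The open ball $N(x)$ of radius $r$ about $x$ lies in $\Omega$.
It is divided into open sets $N^+(x)$ and $N^-(x)$ by a $\frac1{10}$-Lipschitz graph $W(x)$ over $E_x$, which passes through $x$ and consists of points asymptotic to $x$.
For $k\ge k_0$ there are cross-cuts $\Gamma^\pm_k(x)$ of $\Omega$ which miss $x$.
If $H^\pm_k(x)$ denotes the side of $\Gamma_k^\pm(x)$ not containing $x$, then:
\begin{enumerate}
\item $H^+_k(x)$ and $H^-_k(x)$ are disjoint.
\item $H^\pm_k(x)$ increases with $k$, and the union $H^\pm(x)$ contains $N^\pm(x)$.
\item There is a connected set $T_k(x)\subset\Omega$, containing $x$ and both cross-cuts, such that $\diam f^k(T_k(x))\to0$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Boxes.}
We first rescale along the orbit, as in the stable manifold theorem of \cite{CP}.
Write $M_k=M_k(x)$.
At $f^k(x)$ take orthonormal coordinates $(u,v)$ with $v\in E_{f^k(x)}$, oriented so that $Df$ multiplies $u$ by $M_{k+1}/M_k$.
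For $K\ge10$ and $\delta>0$ put
$$\alpha_k=\delta M_kb^{k/4},\qquad\beta_k=K\delta M_k^{-1}b^{k/5},\qquad U=u/\alpha_k,\qquad V=v/\beta_k,$$
and let $R_k$ be the box $\max(|U|,|V|)\le1$.
By regularity, $\alpha_k\le\beta_k\le K\delta b^{7k/40}$.
On $R_k$ we can write
$$f(U,V)=(b^{-1/4}U,0)+e_k(U,V),\qquad e_k(0,0)=0.$$
Three terms contribute to the Lipschitz constant of $e_k$ in the maximum norm.
The linear map from $V$ to $V$ contributes at most $b^{4/5}$, by (\ref{eq:stable}).
The linear map from $U$ to $V$ contributes at most $\|Df\|\alpha_k/\beta_{k+1}\le\|Df\|/(Kb)$.
The nonlinear terms contribute at most $4\|D^2f\|\beta_k^2/\alpha_{k+1}\le4\|D^2f\|K^2\delta/b$.
Choose $K$ large and then $\delta$ small, so that the total is at most $\frac1{10}$ and all boxes lie in $B$.

Then $f(R_k)\subset\{|V|\le\frac1{10}\}$, and points of $R_k$ with $\pm U\ge\frac14$ are mapped to points with $\pm U>1$.
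Call a curve \emph{horizontal} if $V$ is a $1$-Lipschitz function of $U$ along it.
The image of a horizontal curve in $R_k$ is horizontal, and differences in $U$ keep their sign and grow by a factor of at least $9$.
So on each segment $v=\text{const}$ of $R_0$, the points whose $j$th iterate is in $R_j$ for all $j\le k$ form an interval $I_k(v)$.
It has length at most $2\delta9^{-k}$, and $f^k$ maps it to a horizontal curve running across $R_k$.

Let $W(x)$ consist of the points $\bigcap_kI_k(v)$.
No two of them are joined by a horizontal segment, so $W(x)$ is a $1/K$-Lipschitz graph in the coordinates $(u,v)$.
Its iterates satisfy $|U|<\frac14$.

\emph{Cross-cuts.}
The map $(u,v)\mapsto(u,|v|)\in\R^2$ is $1$-Lipschitz.
By Lemma~\ref{lem:content}, it sends $f^{n_0+k}(B)$ to a set of area at most $\pi Cb^{(n_0+k)/2}$.
Fix $n_0$ so large that, for all $k$, this is less than
$$\tfrac14\alpha_k\beta_k=\tfrac14K\delta^2b^{9k/20}.$$
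Then there are numbers $s_k^\pm,\rho^\pm_k\in(\frac12,1)$ for which the discs
$$D_k^\pm=\{U=\pm s^\pm_k,\ |V|\le\rho_k^\pm\}\subset R_k$$
have boundaries disjoint from $f^k(\Omega)$.
Each component of $D^\pm_k\cap f^k(\Omega)$ is therefore a cross-cut of $f^k(\Omega)$.

Since $\Omega$ is a neighbourhood of $\Lambda$, there are $r_1>0$ and $k_0\ge1$, independent of $x$, such that $I_k(v)\subset\Omega$ for $|v|<r_1$ and $k\ge k_0$.
Each of these intervals has exactly one point mapped by $f^k$ into $D_k^+$.
As before, these points form a Lipschitz graph over $\{|v|<r_1\}$, so their images lie in a single component of $D_k^+\cap f^k(\Omega)$.
Let $\Gamma_k^+$ be the preimage of this component under $f^k$, and define $\Gamma^-_k$ in the same way.

The set $T_k=\Gamma_k^-\cup I_k(0)\cup\Gamma_k^+$ is mapped by $f^k$ into $R_k$, which gives (3).
The two cross-cuts are disjoint, and the segment $I_k(0)$ shows that each lies on the side of the other which contains $x$.
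This gives (1).

Next, $f(D_k^+)$ misses $R_{k+1}$, so $\Gamma_k^+$ and $\Gamma^+_{k+1}$ are disjoint.
The part of $I_k(0)$ from $x$ to $\Gamma^+_k$ crosses $\Gamma^+_{k+1}$ exactly once.
Hence $\Gamma_k^+\subset H^+_{k+1}$, while $\Gamma^+_{k+1}$ misses $H^+_k$.
It follows that $H_k^+\subset H^+_{k+1}$.

Finally, choose $r<r_1$, independent of $x$, so small that $N(x)\subset\Omega$ and $f^j(N(x))\subset R_j\cap\{|U|<\frac12\}$ for $j\le k_0$.
Let $N^+(x)$ be the part of $N(x)$ on the side of $W(x)$ where $u$ is larger.
Join $y\in N^+(x)$ to a point $w\in W(x)$ by a segment on which $v$ is constant.
There is a first time $k$ at which $f^k(y)$ has $U>s_k^+$, and $k>k_0$.
The segment lies in $I_{k-1}(v)$, and its $k$th iterate is horizontal, so it crosses $\Gamma_k^+$ exactly once.
The point $w$ is joined to $x$ in $W(x)\cap\Omega$, which misses $\Gamma^+_k$.
Thus $y\in H_k^+$.
The same arguments apply with the minus sign, and (2) follows.
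\end{proof}

\begin{corollary}
\label{cor:touch}
If a continuum $L\subset\Lambda$ meets $H^+(x)$ but is not contained in it, then $\dist(f^k(x),f^k(L))\to0$.
The same holds for $H^-(x)$.
\end{corollary}

\begin{proof}
$L$ meets $\Gamma^+_k(x)$ for all large $k$.
\end{proof}

\subsection{Ordering the Cross-Cuts}

Partition the pairs (point of $\Lambda$, hyperplane) into $J$ Borel sets, in each of which the points are within $r/100$ of one another and the hyperplanes make angles less than $1/100$.
The number $J$ depends only on $f$.
The regular points of a slow measure $\nu$ are thereby divided into $J$ sets, which we call \emph{cells}.
By Lemma~\ref{lem:regular}, some cell $G$ has
\begin{equation}
\label{eq:cell}
\nu(G)\ge2/(3J).
\end{equation}

\begin{definition}[Typical tuples]
A finite tuple of distinct points of $\Lambda$ is \emph{typical} if it is recurrent under $f\times\dots\times f$, and if for any three of its points, $\dist(f^k(x),f^k[a,c])\to0$ implies $x\in[a,c]$.
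\end{definition}

By Poincar\'e recurrence for $\nu\times\dots\times\nu$, almost every tuple of distinct points is typical.
No two points of a typical tuple are asymptotic.

\begin{lemma}
\label{lem:order}
Each cell has a partial order which is linear on every typical tuple.
If $a<x<c$ in such a tuple, then one of $a$ and $c$ lies in $N^-(x)$ and the other in $N^+(x)$, and $x\in[a,c]$.
\end{lemma}

\begin{proof}
Use the coordinates $(u,v)$ at one point of the cell.
The cylinder $|u|,|v|\le r/4$ lies in $N(x)$ for every $x$ in the cell, and $W(x)$ crosses it as a graph over the whole disc $|v|\le r/4$.
Put $x<x'$ if the graph of $x$ lies strictly below that of $x'$.
Points which are not asymptotic have disjoint graphs, so they are comparable.
The last assertion follows from Corollary~\ref{cor:touch}.
\end{proof}

\subsection{Entropy}

The cross-cuts $\Gamma_k^+(x)$, for finitely many $x$ and one large $k$, now take the place of the stable curves of a trellis.
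If we collapse them to points, as in \cite{Collins}, we obtain a divided interval, and the next proof finds two disjoint parts of it each of which is mapped across the whole.
The hypothesis is a form of indecomposability of the hull, a property linked to odd periods of interval maps by Barge and Martin \cite{BM}.

\begin{theorem}[Forcing]
\label{thm:force}
Let $a<x_1<\dots<x_6<c$ be a typical tuple in a cell.
Suppose that among any three of the $x_i$ there are two whose hull contains both $a$ and $c$.
Then $\htop(f)>0$.
\end{theorem}

\begin{proof}
Take closed balls $A$ and $A'$ about $a$ and $c$, so small that for each $i$ one lies in $N^-(x_i)$ and the other in $N^+(x_i)$.
Suppose $a,c\in[x_i,x_j]$.
For $n$ large, every path in $f^n(B)$ from $x_i$ to $x_j$ meets both $A$ and $A'$.
Otherwise a Hausdorff limit of such paths would be a subcontinuum of $\Lambda$ containing $x_i$ and $x_j$ but missing $a$ or $c$.
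Fix an $n$ which serves for all these pairs.
Choose disjoint balls $B_i\subset f^n(B)\setminus(A\cup A')$ about the $x_i$.
Then any path in $f^n(B)$ which meets three of the $B_i$ meets both $A$ and $A'$.

By recurrence and Theorem~\ref{thm:cut}, there is $k\ge n$ such that each $\Gamma^+_k(x_i)$ separates $A$ from $A'$ in $\Omega$ and is mapped by $f^k$ into $B_i$.
These cross-cuts are disjoint, so their sides containing $A$ are nested.
Label them $\Gamma_1,\dots,\Gamma_6$ in order from $A$ to $A'$.
Let $X_0$ be the union of $\Gamma_3$ with its side containing $A$, and $X_1$ the union of $\Gamma_4$ with its side containing $A'$.
These are disjoint closed subsets of $\Omega$.

A path in $\Omega$ from $A$ to $A'$ has a subpath in $X_0$ meeting $\Gamma_1,\Gamma_2,\Gamma_3$, and a subpath in $X_1$ meeting $\Gamma_4,\Gamma_5,\Gamma_6$.
The image of either under $f^k$ again contains a path from $A$ to $A'$.
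By induction, every finite word on $\{0,1\}$ is an itinerary for $f^k$ through the disjoint compact sets $X_i\cap f^k(\overline\Omega)$.
Hence $\htop(f^k)\ge\log2$.
\end{proof}

%*****************************************************************

\section{Combinatorics of Zero Entropy}
\label{sec:Combinatorics}

From now on $\htop(f)=0$.

\subsection{Cyclic Partitions}

In this subsection $b\le10^{-4}$, the measure $\nu$ is slow, and $G$ is a cell satisfying (\ref{eq:cell}).
We find a structure like that of the zero-entropy cycles of tree maps described by Blokh \cite{Blokh}.

\begin{definition}[Cyclic partition]
A \emph{cyclic partition of length $n$} is a partition of $\Lambda$, up to null sets, into $n$ Borel \emph{pieces} which are cyclically permuted by $f$.
\end{definition}

\begin{lemma}
\label{lem:split}
Let $P$ be a piece of a cyclic partition of length $n$, and suppose $P$ is not a single atom.
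Then for some $q\ge2$ it splits into $q$ pieces of a cyclic partition of length $nq$, in one of the following ways.
\begin{enumerate}
\item Each new piece agrees with a convex set almost everywhere on $P$.
If $q\ge3$, then $[u,v]$ contains almost all of $P$ for almost all $u,v$ in different new pieces.
\item $q\ge3$, and the complement of each new piece agrees with a convex set almost everywhere on $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
The statement is invariant under $f$, so we may assume $\nu(G\cap P)>0$.
We measure sets by the normalised restriction of $\nu$ to $P$, which is ergodic for $f^n$.

For $w\in\Lambda$, the condition $w\notin[u,v]$ is an equivalence relation between points $u,v$ of $\Lambda\setminus\{w\}$, and its classes are convex.
The largest measure of a class is an invariant function of $w$, so it equals a constant $\kappa$ almost everywhere.
A convex Borel set of measure less than $1$ misses some $w$ with this value, so its measure is at most $\kappa$.

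We claim that $0<\kappa<1$.
This is clear if $\nu$ is periodic.
Otherwise, $\kappa=1$ would mean that $w\notin[u,v]$ for almost every triple in $P$, contradicting Lemma~\ref{lem:order} in $G\cap P$.
And $\kappa=0$ would mean that $w\in[u,v]$ for almost every triple, contradicting Theorem~\ref{thm:force}.

Consider the convex Borel sets of measure exactly $\kappa$, up to null sets.
They are permuted by $f^n$.
If two of them overlap in positive measure, their union is convex, so it has measure $\kappa$ or $1$.

If $\kappa>\frac12$, any two overlap, so their complements are equal or disjoint.
By ergodicity the complements form a single cycle which partitions $P$, and we have case (2).

If $\kappa\le\frac12$, two overlapping sets cannot have full union.
So the sets themselves form a cycle $A_1,\dots,A_q$ which partitions $P$.
Suppose $q\ge3$, $u\in A_1$ and $v\in A_2$.
The convex set $A_1\cup[u,v]\cup A_2$ has measure greater than $\kappa$, so $[u,v]$ contains almost all of $A_3,\dots,A_q$.
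Choose $w\in A_3\cap[u,v]$.
The same argument, applied to the subsets $[u,w]$ and $[w,v]$ of $[u,v]$, shows that $[u,v]$ contains almost all of $A_2$ and $A_1$.
This is case (1).
\end{proof}

Starting from the trivial partition, we obtain nested cyclic partitions of lengths $q_1,\ q_1q_2,\ \dots$.
If $\nu$ has period $p$, the process stops with $p=q_1\cdots q_k$.
If $\nu$ is non-atomic, it goes on for ever.

\begin{lemma}
\label{lem:count}
$\prod_i(q_i/2)\le18J$.
\end{lemma}

\begin{proof}
Consider one splitting of a piece $P$.
We claim that, apart from a null set of tuples, $G\cap P$ does not contain twelve distinct points with at most four in each new piece.
Such points would force $q\ge3$.
Let $a$ and $c$ be the least and the greatest of them.
In case (2) of Lemma~\ref{lem:split}, one of the twelve lies in a piece containing neither $a$ nor $c$.
It is then not in $[a,c]$, contrary to Lemma~\ref{lem:order}.
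In case (1), from the other ten points we can select six with at most two in each piece, contrary to Theorem~\ref{thm:force}.

If $\nu$ is non-atomic, it follows that at most two of the new pieces meet $G$ in positive measure.
Hence $\nu(G)\le\prod_{i\le k}(2/q_i)$ for every $k$.

If $\nu$ is periodic, let $g_i$ be the largest number of points of $G$ in a piece of the $i$th partition.
The claim gives $g_{i-1}\le2g_i+11$, and $g_k=1$.
So $g_0\le12\cdot2^k$, and $\nu(G)\le12\prod(2/q_i)$.
In both cases the lemma follows from (\ref{eq:cell}).
\end{proof}

Since $q\le(q/2)^3$ for $q\ge3$, we obtain a uniform bound.

\begin{corollary}
\label{cor:odd}
The period of a slow periodic orbit has odd part at most $(18J)^3$.
\end{corollary}

\subsection{Ergodic Measures}

\begin{theorem}
\label{thm:measures}
Let $f$ be an area-contracting map with zero entropy, in any dimension, and let $\nu$ be a non-atomic ergodic measure.
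Then for some odd $m$, the system $(f,\nu)$ is isomorphic to addition of $(1,1)$ on $\Z/m\times\Z_2$ with Haar measure.
\end{theorem}

\begin{proof}
Suppose first that $b\le10^{-4}$ and $\nu$ is slow.
By Lemma~\ref{lem:count}, $q_i=2$ for all large $i$.
So the cyclic partitions define a factor of the required kind, and we must show that it is the whole system.

If it is not, the relatively independent self-joining of $\nu$ over this factor gives positive measure to the complement of the diagonal.
Let $\tau$ be its normalised restriction to that complement.
Then $\tau$ is invariant, both its marginals are $\nu$, and for $\tau$-almost every $(y,y')$ the two points share a piece of every partition.

Let $(x,x')$ and $(y,y')$ be independent, with law $\tau$.
Almost surely there is a first partition which separates $x$ from $y$.
In either case of Lemma~\ref{lem:split}, some convex set then contains $y$ and $y'$ but not $x$.
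So $x\notin[y,y']$, and by recurrence $\dist(f^k(x),f^k[y,y'])$ does not tend to zero.
If $x$ is regular, Corollary~\ref{cor:touch} gives
\begin{equation}
\label{eq:sides}
y\in H^\pm(x)\iff y'\in H^\pm(x).
\end{equation}
The same holds with $x'$ in place of $x$.

By Lemma~\ref{lem:regular}, $x$ and $x'$ are both regular with probability at least $\frac13$.
For almost every such pair, each of its neighbourhoods contains a set of pairs $(y,y')$ of positive measure with $y\in N^+(x)$, and likewise for each of the conditions $y\in N^-(x)$, $y'\in N^+(x')$ and $y'\in N^-(x')$.
To see this, fix a cell and a member of a countable base of $\Lambda\times\Lambda$.
Among the pairs in this open set with first point in the cell, almost any two are strictly ordered by their first points.
By Fubini's theorem, those with only a null set above them, or only a null set below them, form a null set.

Fix such a pair $(x,x')$ which is also recurrent.
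By (\ref{eq:sides}), $x'$ lies in the closure of both $H^+(x)$ and $H^-(x)$.
These sets are open and disjoint, so $x'$ belongs to neither.
Similarly $x\notin H^\pm(x')$.
Almost no $y'$ is asymptotic to $x'$, so we can also find $y'\in H^+(x)$ which lies in $N^+(x')$ or $N^-(x')$, say the former.
By recurrence and Theorem~\ref{thm:cut}, there is a $k$ with
$$y'\in H_k^+(x)\cap H_k^+(x'),\qquad T_k(x)\cap T_k(x')=\emptyset.$$
The connected set $T_k(x')$ misses $\Gamma^+_k(x)$ and contains $x'$, so it misses $H^+_k(x)$.
Hence the connected set $H_k^+(x)\cup T_k(x)$ misses $\Gamma_k^+(x')$.
But it contains $y'$ and $x$, which lie on different sides of $\Gamma^+_k(x')$.
This contradiction proves the theorem for slow measures.

In general $\lambda_1=0$ by Theorem~\ref{thm:katok}, so $\frac1n\int\log^+\|Df^n\|\,d\nu\to0$.
For $n$ large, some ergodic component of $\nu$ under $f^n$ is therefore slow for $f^n$.
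The finitely many components are isomorphic to one another.
So $f^n$, and hence $f$, has discrete spectrum consisting of roots of unity whose orders have bounded odd part.
The Halmos--von Neumann theorem completes the proof.
\end{proof}

\subsection{Periodic Orbits}

Sinks are never slow.
We deal with them by the index calculation of Shub and Sullivan \cite{SS}.

\begin{lemma}
\label{lem:sinks}
If the periods of the orbits other than sinks have bounded odd part, then so do all periods.
\end{lemma}

\begin{proof}
Let $m$ be the least common multiple of these odd parts, and suppose some period has odd part not dividing $m$.
Then an iterate $g$ of $f^m$ has a point of odd prime period $\ell$, and all points of period $\ell$ for $g$ are sinks.
We have
$$z-g^\ell(z)=S(z)\,(z-g(z)),\qquad S(z)=\sum_{j=0}^{\ell-1}\int_0^1Dg^j\big(z+t(g(z)-z)\big)\,dt.$$
At a fixed point of $g$, the eigenvalues of $S$ are $1+\lambda+\dots+\lambda^{\ell-1}$, where $\lambda$ is an eigenvalue of $Dg$.
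This is positive for real $\lambda$, and nonreal $\lambda$ come in conjugate pairs inside the unit circle.
So $\det S>0$ on a neighbourhood of the fixed point set of $g$.
On this neighbourhood $g$ and $g^\ell$ have the same fixed points and the same total index.
Both maps have index $1$ on $B$.
This is impossible, since each remaining fixed point of $g^\ell$ is a sink and has index $1$.
\end{proof}

\begin{theorem}
\label{thm:periods}
Let $f$ be an area-contracting map with zero entropy, in any dimension.
Either the periods of $f$ have bounded odd part, or some saddle is accumulated by periodic orbits whose periods tend to infinity.
\end{theorem}

\begin{proof}
If the odd parts are unbounded, Lemma~\ref{lem:sinks} gives orbits $O_j$, none of them a sink, whose periods have odd parts tending to infinity.
We may assume that their invariant measures converge to a measure $\nu$.
Suppose the support of $\nu$ contains no saddle.
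By Theorem~\ref{thm:katok}, almost every ergodic component of $\nu$ has $\lambda_1\le0$.
So there is an $n$ with $b^n\le10^{-4}$ and
$$\int\log^+\|Df^n\|\,d\nu<|\log b^n|/240.$$
For large $j$, the set $O_j$ then contains an orbit of $f^n$ which is slow for $f^n$.
This contradicts Corollary~\ref{cor:odd}.
\end{proof}

%*****************************************************************

\section{Maps of the Disc}
\label{sec:Disc}

We now exclude the second alternative of Theorem~\ref{thm:periods} when $d=2$.

\begin{theorem}
\label{thm:saddle}
If $d=2$ and $\htop(f)=0$, no saddle is accumulated by periodic orbits whose periods tend to infinity.
\end{theorem}

For mildly dissipative maps this follows from \cite{CPT}.
Here we build a finite heteroclinic trellis, possibly with tangencies, and find a horseshoe near it by the mechanism of Gavrilov and Shilnikov \cite{GS}.
Until the theorem is proved, suppose that orbits $O_n$, with periods tending to infinity, converge in the Hausdorff metric to a set $Y$ containing a saddle.
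We are free to pass to subsequences, and to replace $f$ by an iterate and the $O_n$ by suborbits.

\subsection{Quadrants}

We may assume that $f$ preserves orientation and fixes the saddle with positive eigenvalues.
Extend $f$ to the sphere by a repelling disc.
Replace the saddle by a disc bounded by its circle of directions, and extend the action on this circle radially.
The resulting homeomorphism has zero entropy and at least four fixed points, and the $O_n$ accumulate on both a stable and an unstable direction.
By Theorem~\ref{thm:LT}, after passing to an iterate, \emph{every recurrent point of $Y$ is fixed}.
Since $Y$ contains no sink, we may take the eigenvalues at these points to satisfy $0<\mu<1\le\lambda$ and $\lambda\mu<1$.

Each such point is the centre of a square $|x|,|y|\le\delta$ in a $C^1$ chart in which
$$f(x,y)=(\varphi(x),\psi(x,y)),\qquad\psi(x,0)=0,$$
and $\log\partial_y\psi$ is Lipschitz.
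Indeed, after cutting off the nonlinear terms, the invariant section theorem \cite{HPS} gives a $C^1$ strong stable line field.
We let $y$ be arclength along its integral curves, measured from a centre-unstable curve.
For small $\delta$ we have $0<\varphi'\le\lambda'$ and $0<\partial_y\psi\le\mu'$, where $\lambda'>1$ and $\lambda'\mu'<1$.

An orbit which stays in the square converges to a fixed point.
If $\varphi(x_0)\le x_0$ for some $x_0\in(0,\delta]$, the strip $0\le x\le x_0$ is forward invariant, so it misses the $O_n$.
The same applies on the left.
Hence the fixed points in $Y$ are isolated from one another, and so finite in number.
We take $\delta$ so small that each square and its image are disjoint from the other squares.

\begin{definition}[Quadrants]
A \emph{quadrant} is a set $Q=(0,\delta]^2$ in one of these charts, after reflecting the axes if necessary.
Its \emph{stable side} is $\{0\}\times(0,\delta)$ and its \emph{unstable side} is $(0,\delta]\times\{0\}$.
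It is \emph{active} if the least value of $x$ on $O_n\cap Q$ tends to zero.
\end{definition}

We pass to a subsequence along which this value is bounded away from zero in all other quadrants.
There is at least one active quadrant.
In an active quadrant $\varphi(x)>x$, and the iterates of the unstable side form a curve $W_Q\subset\Lambda$, the \emph{branch} of $Q$.
Every point of $Q$ eventually leaves on the right.
We call its last position before leaving its \emph{exit point}, and the $y$-coordinate there its \emph{exit height}.

\begin{lemma}
\label{lem:passage}
There are $C,\eta>0$ such that the exit height of a point $(x,y)$ in an active quadrant is at most $Cx^{1+\eta}$.
Further, compare $(x,y)$ with a point $(x',y')$ for which $y'\ge y_0>0$.
As $x/x'\to0$, the extra time which $(x,y)$ takes to leave tends to infinity, and the ratio of its exit height to that of $(x',y')$ tends to zero, uniformly for fixed $y_0$.
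\end{lemma}

\begin{proof}
The first statement follows from $\lambda'\mu'<1$.
For the second, let $n$ be such that $\varphi^n(x)\le x'<\varphi^{n+1}(x)$.
Then $n\to\infty$, and $f^n(x,y)$ has height at most $\delta(\mu')^n$.
From then on its orbit stays within one fundamental interval of $\varphi$ of the orbit of $(x',y')$, and both heights decrease geometrically.
So the distances between the two orbits, and from each to the axis, have uniformly bounded sums.
Since $\log\partial_y\psi$ is Lipschitz, the two heights are contracted by comparable factors.
\end{proof}

\subsection{The Transition Graph}

\begin{definition}[Transitions and strong edges]
Let $Q$ and $Q'$ be active.
A \emph{transition} from $Q$ to $Q'$ consists of points $w_n\in Q$ tending to a point $w$ of the unstable side, and a time $t$, such that $f^t(w_n)\in Q'$ and $z=f^t(w)$ lies on the stable side of $Q'$.
A \emph{strong edge} from $Q$ to $Q'$ is an arc of $W_Q$ with one end on the stable side of $Q'$ and all other points in the interior of $Q'$.
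\end{definition}

Transitions arise as follows.
Suppose $w_n\in Q$ have non-convergent forward orbits, and lie in $O_n$ or in $Y$.
Suppose they tend to a point $w$ of the unstable side whose orbit converges to a fixed point.
Then the late iterates of $w$ have $x=0$, for otherwise nearby orbits would be trapped in a strip and converge too.
The corresponding iterates of $w_n$ have $x\ne0$.
So a subsequence lies in one quadrant, which is active, and we have a transition.

\begin{lemma}
\label{lem:types}
Suppose there is a transition, but no strong edge, from $Q$ to $Q'$.
After increasing $t$, one of the following holds.
\begin{enumerate}
\item \emph{Connection.} $f^t$ maps $[\varphi^{-1}(\delta),\delta]\times\{0\}$ into the stable side of $Q'$, and maps nearby points of $Q$ into $Q'$.
\item \emph{Tangency.} An arc of $W_Q$ through $z$ is a graph $x=\gamma(y)\le0$ over a compact subinterval of $(0,\delta)$, with $\gamma<0$ at both ends.
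Points of $Q$ near the preimage of this arc are mapped to its right.
\end{enumerate}
In case (2), the stable side of $Q'$ is not contained in $\Lambda$.
\end{lemma}

\begin{proof}
Let $I$ be the maximal arc of $W_Q$ through $z$ which lies in the strong stable curve of the corner of $Q'$.
It may be a single point.
If $I$ contains a point together with its image, then $I=W_Q$ by invariance, and we have (1).
Otherwise $I$ is compact, and after iteration it lies in the stable side.
As there is no strong edge, $x\le0$ on a slightly longer arc, and we have (2).
In both cases the points $w_n$ determine the side to which $Q$ is mapped.

If the stable segment from $z$ to $f(z)$ lies in $\Lambda$, then by Lemma~\ref{lem:tree} it equals the arc of $W_Q$ with the same ends, so we are in case (1).
\end{proof}

The \emph{transition graph} has the active quadrants as vertices, and the strong edges, connections and tangencies as edges.
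No cycle consists only of connections, since by Lemma~\ref{lem:tree} there is no simple closed curve in $\Lambda$.
We say that a path \emph{crosses} a rectangle if it lies in the rectangle and joins its left and right sides.

\begin{lemma}
\label{lem:run}
Let $Q_1,\dots,Q_j$, $j\ge1$, be joined in succession by connections, and let $y_0,\delta_0\in(0,\delta)$.
For every large $A$ there is a $C$ such that, for every small $\rho>0$, the following holds for some $T$ and some $c>0$.
Each path crossing
$$R(\rho)=[\rho,A\rho]\times[y_0,\delta]\subset Q_1$$
has a subpath whose $T$th iterate crosses $[\delta_0,\delta]\times[c,C\rho^{1+\eta}]\subset Q_j$.
\end{lemma}

\begin{proof}
A connection sends an exit point of small height $h$, in a fixed time, to a point of the next quadrant with $x$ comparable to $h$ and with $y$ bounded below.
By Lemma~\ref{lem:passage}, every point of $R(\rho)$ therefore passes through $Q_1,\dots,Q_j$.
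Its height is at most $C\rho^{1+\eta}$ while it is in the part $x\ge\delta_0$ of $Q_j$.

Apply the second part of Lemma~\ref{lem:passage} in each quadrant in turn.
By taking $A$ large, we make every point of the left side of $R(\rho)$ lag as far as we like behind every point of the right side.
So there is a time $T$ at which the right side has left $Q_j$, while the left side has not yet reached $x=\delta_0$ there.

Extend the map $\varphi$ of $Q_j$ to a homeomorphism of $(0,\infty)$ with $\varphi(x)>x$.
For $p\in R(\rho)$, put $\xi(p)=\varphi^{T-s}(x(f^s(p)))$, where $s$ is any time during the passage of $p$ through $Q_j$.
Then $\xi$ is continuous, less than $\delta_0$ on the left side, and greater than $\delta$ on the right side.
Where $\delta_0\le\xi\le\delta$, the point $f^T(p)$ lies in $Q_j$ and has $x=\xi(p)$.
Its height is bounded below by compactness.
Take a subpath on which $\xi$ runs across $[\delta_0,\delta]$.
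\end{proof}

\begin{lemma}
\label{lem:nocycle}
No cycle of the transition graph contains a strong edge.
\end{lemma}

\begin{proof}
Suppose a cycle ends with a strong edge.
Divide it into blocks, each consisting of some connections followed by one edge of another kind.
Each of these last edges comes with an arc of a branch.
Choose $\delta_0$ so that each arc lies in a forward iterate of $[\delta_0,\delta]\times\{0\}$, and $y_0$ so that $y>y_0$ on each arc.
Use the same $A$ for all blocks.

Say that one rectangle \emph{covers} another if there is a time at which every path crossing the first has a subpath mapped to a path crossing the second.
By Lemma~\ref{lem:run}, a path crossing $R(\rho)$ at the start of a block produces a path which follows the arc of that block, at distance at most $C'\rho^{1+\eta}$.
If the arc is a strong edge, it follows that $R(\rho)$ covers $R(\rho')$ in the next quadrant whenever
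$$C'\rho^{1+\eta}\le\rho'\le\rho_0,$$
where $\rho_0>0$ is fixed and the time does not depend on $\rho'$.
If the arc is a tangency, the new path has its ends in $x<0$, and passes to the right of $z$ at a distance bounded below in terms of $\rho$.
So $R(\rho)$ covers $R(\rho')$ for all small enough $\rho'$.

In either case we can take $\rho'\le\rho$ when $\rho$ is small.
Going round the cycle, and using the final strong edge, we find that each of the disjoint rectangles $R(\rho)$ and $R(2A\rho)$ covers both of them, at a time which depends only on the rectangle we start from.
Hence there are $2^n$ orbits which are uniformly separated within time $O(n)$, and $\htop(f)>0$.
\end{proof}

\begin{lemma}
\label{lem:wander}
Let $Q$ be active.
If some $w\in W_Q\cap Y$ has a non-convergent forward orbit, then there is a strong edge from $Q$.
\end{lemma}

\begin{proof}
Let $Z$ be the open complement of the squares.
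An orbit in $Y$ fails to converge exactly when it visits $Z$ infinitely often.
Consider the Hausdorff limits of sequences of segments of the forward orbit of $w$ in which the number of visits to $Z$ tends to infinity.
This family is nonempty and closed, so it has a member $X$ which is minimal for inclusion.

Fix segments converging to $X$.
Suppose $p$ is a limit of points of these segments, each followed in its segment by a number of visits to $Z$ tending to infinity.
The forward orbit of $p$ lies in $X$, and we claim that it converges.
Otherwise $\omega(p)$ belongs to our family, so $\omega(p)=X$ contains $p$.
Then $p$ is recurrent, hence fixed, a contradiction.

Start with a limit $p$ of first visits to $Z$.
The segments follow $p$ towards a fixed point, and must then leave its square through an active quadrant.
The claim applies again to a limit of their exit points, and so on.
This gives an infinite sequence of transitions, and hence a cycle of transitions in each of which the points $w_n$ lie on the orbit of $w$.
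By Lemmas~\ref{lem:types} and \ref{lem:nocycle}, the cycle consists of connections and at least one tangency.

Let $Q_1$ be the target of a tangency in the cycle.
Follow the connections $Q_1,\dots,Q_j$ up to the next tangency, from $Q_j$ to $Q'$, with point $z$ and arc $\gamma$.
Some point of the stable side of $Q_1$ is outside $\Lambda$, and so is a short horizontal segment issuing from it.
By Lemma~\ref{lem:run}, an iterate of this segment contains a path $\sigma$ which runs close to $\gamma$, on its right, and has both ends in $x<0$.
The path $\sigma$ is disjoint from $\Lambda$.

Together with the stable side of $Q'$, the path $\sigma$ encloses all points of $Q'$ sufficiently near $z$.
The orbit of $w$ contains such a point.
Follow $W_Q$ from it towards the corner of $Q$.
We must leave the enclosed region, and we cannot cross $\sigma$ since $W_Q\subset\Lambda$.
So we reach the stable side of $Q'$, and the arc we have followed is a strong edge.
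\end{proof}

\subsection{Periods}

\begin{proof}[Proof of Theorem~\ref{thm:saddle}]
Choose a minimal nonempty set $\mathcal C$ of active quadrants which no edge leaves.
Every edge from a member of $\mathcal C$ lies on a cycle.
By Lemma~\ref{lem:nocycle}, there is no strong edge from a member of $\mathcal C$.

Let $x_n$ be the least value of $x$ at points of $O_n$ in the quadrants of $\mathcal C$.
Then $x_n\to0$, and we may assume it is always attained in the same quadrant $Q$.
The corresponding exit points $w_n$ have height at most $Cx_n^{1+\eta}$, and we may assume they converge to $w\in W_Q\cap Y$.
By Lemma~\ref{lem:wander} the orbit of $w$ converges, so we have a transition to some $Q'\in\mathcal C$.

The point $f^t(w_n)\in O_n\cap Q'$ has $x\ge x_n$.
If $w_n'$ is the projection of $w_n$ to the unstable side of $Q$, then $f^t(w'_n)$ has
$$x\ge x_n-C'x_n^{1+\eta}>0$$
for large $n$.
So the arc of $W_Q$ from $f^t(w)$ to $f^t(w_n')$ contains a strong edge, a contradiction.
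\end{proof}

Combining Theorems~\ref{thm:periods} and \ref{thm:saddle}, we obtain the restriction conjectured by Tresser.

\begin{theorem}
\label{thm:disc}
Let $f$ be a $C^2$ embedding of the closed disc into its interior, with $|\det Df|<1$ and $\htop(f)=0$.
Then there is an odd number $m$ such that every period of $f$ divides $m2^k$ for some $k\ge0$.
\end{theorem}

%*****************************************************************

\section{Examples}
\label{sec:Examples}

\begin{example}[H\'enon maps]
Let $h(x,y)=(p(x)-cy,x)$, where $p$ is a real polynomial of degree at least two and $0<|c|<1$.
Suppose $h$ has zero entropy on its set of bounded orbits.
We reduce to a map of the disc; a reduction of this kind is also made in \cite{CPT}.

Choose $R$ so that $|p(x)|\ge4|x|$ for $|x|\ge R$.
All bounded orbits lie in the square $|x|,|y|\le R$.
Let $\tilde p$ be smooth, equal to $p$ on $[-R,R]$, of modulus at least $4R$ elsewhere, and locally constant for $|x|\ge2R$.
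Let $\chi:\R\to(-R,R)$ be smooth and equal to $cy$ on $[-R,R]$, with $0<|\chi'|\le|c|$.
Then $f(x,y)=(\tilde p(x)-\chi(y),x)$ contracts area, and embeds a large ellipse $4x^2+y^2\le L^2$ in its interior.

Once an orbit of $f$ has $|x|\ge R$, it has $|x|\ge3R$ at all later times.
The sign of $x$ then determines the next sign, and since $\chi$ is a contraction the orbit converges to one of period at most two.
So $\htop(f)=0$.
Hence the periods of $h$ lie in finitely many doubling sequences, for the whole range $0<|c|<1$.
\end{example}

\begin{example}[Renormalisation in higher dimensions]
Any embedding which is $C^1$-close to a map of rank at most one is area-contracting, so there are examples in every dimension.
Suppose an area-contracting map has nested nonempty compact sets $K_j$ and integers $n_j\to\infty$ such that $K_j,\dots,f^{n_j-1}(K_j)$ are disjoint and $f^{n_j}(K_j)\subset K_j$.
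The intersection of the orbits of the $K_j$ carries an ergodic measure with cyclic partitions of all the lengths $n_j$.
By Theorem~\ref{thm:measures}, either $n_{j+1}/n_j$ is a power of two for all large $j$, or the entropy is positive.
In particular, an infinite cascade of period triplings forces positive entropy.
\end{example}

\begin{example}[The role of the hypotheses]
Contraction of volume is not enough when $d\ge3$.
Let $g$ be a zero-entropy embedding of the disc into its interior which is an integrable twist on a smaller disc.
For small $\epsilon$ the map $(z,t)\mapsto(g(z),\epsilon t)$ contracts volume, but it has irrational rotations and orbits of all large periods.

Simple connectivity is also needed.
An irrational rotation of an attracting circle gives an embedding of the annulus which contracts area, has zero entropy, and fails the conclusion of Theorem~\ref{thm:measures}.
\end{example}

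%*****************************************************************

\section{Further Study}
\label{sec:Further}

The main problem left open here is whether Theorem~\ref{thm:disc} holds in every dimension.
By Theorem~\ref{thm:periods}, a negative answer to the following question would suffice.

\begin{question}
Can a saddle of a zero-entropy area-contracting map in dimension $d\ge3$ be accumulated by periodic orbits of unbounded period?
\end{question}

Section~\ref{sec:Disc} uses the plane through Theorem~\ref{thm:LT}, and through the fact that a branch has two sides.
Theorem~\ref{thm:cut} does not help, since orbits which linger near a saddle need not be slow.

For the disc, we have shown which periods can occur, but not which ones must.
For mildly dissipative maps it is proved in \cite{CPT} that a map on the boundary of positive entropy has infinitely many periods, and that these eventually fill whole doubling sequences.
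One would like to recover both facts from approximate trellises.

Finally, the bound in Corollary~\ref{cor:odd} is explicit, but the passage to all periodic orbits uses compactness.
An effective version would bound the number $m$ of Theorem~\ref{thm:disc} for H\'enon maps in terms of the Jacobian.
A single periodic orbit could then certify that the entropy is positive.

%*****************************************************************

\end{document}
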